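\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,cite}
\usepackage[margin=2cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Cov}{\operatorname{Cov}}
\title{Proof of a second-order transition for wide antiferromagnetic
single-walled Ising nanotubes in a magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section*{Abstract}
The order of the transition of the single-walled Ising nanotube with equal
antiferromagnetic couplings is determined rigorously in an arbitrary uniform
field. A true transition requires the number $n$ of spins in a layer to grow,
and the limit is the square-lattice antiferromagnet. At every temperature and
field, the correlation length along the tube is shown to be bounded, of order
$n$, or at least exponential in $n$. Every boundary point of the ordered phase
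is of the second kind. At such a point the Gibbs state is unique, the staggered
magnetization vanishes at least as fast as a power law, there is no latent heat,
and the staggered susceptibility diverges. The transition is therefore of second
order on the whole phase boundary. The same proof shows that the transition of
the hard-square lattice gas is continuous.

\medskip\noindent
Key words: Nanotube, Ising antiferromagnet, hard squares, crossing
probabilities, order of transition.

\section{Introduction}
A magnetic nanotube lies between a chain and a plane, and the Ising model is the
simplest setting in which to ask how it orders. Arul Anne Elden and Ponmurugan
\cite{EP} simulated a tube with six spins per layer by the Metropolis and
Wang--Landau methods. From a smooth entropy and a single-peaked energy
distribution they concluded that the ferromagnet and the G-type (N\'eel)
antiferromagnet have second-order transitions, also in a field. At fixed
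circumference, however, the free energy is analytic by the Perron--Frobenius
theorem, so such data describe a crossover (see \cite{SKK} for the same issue in
effective-field theory). The question becomes sharp when the circumference tends
to infinity. In zero field it is then settled by the exact solution
\cite{Ons}, and the ferromagnet has no transition in a nonzero field \cite{LY}.
This leaves the antiferromagnet in a field, for which no exact solution is known.

Series expansions and transfer-matrix scaling indicate a continuous transition
for this model and for its zero-temperature limit, the hard-square gas
\cite{BET,BW}. Rigorous work has dealt with the phases on either side. Dobrushin
\cite{Dob} proved order at low temperature, and for hard squares at high
activity. Regions of uniqueness were found in \cite{DKS,vdB,DSS}. Georgii and
Higuchi \cite{GH} showed that there are at most two extremal Gibbs states, which
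still allows the order parameter to jump. Recently Jiang and Lang \cite{JL}
proved, in all dimensions $d\ge2$, that zero-field order survives a small field
at every temperature below the critical one. Continuity does not follow from
general principles, since the hard-core gas has a first-order transition on
biregular trees \cite{DSTan}. To the author's knowledge, it has not been proved on
the square lattice at any nonzero field, or for hard squares.

Two techniques are combined here. The first adapts the renormalization of
crossing probabilities of Duminil-Copin and Tassion \cite{DT}, which was
developed for the random-cluster model after the dichotomies of
\cite{DST,DGPS}. The plan of Lemmas \ref{rsw}--\ref{dec} is theirs. The field
destroys spin-flip symmetry, but a flip combined with a suitable reflection or
rotation survives. This symmetry is used as in \cite{Rus,GH}, together with
symmetric domains of the kind used in \cite{BD}. The second technique is the
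two-replica representation of Chayes, Machta and Redner \cite{CMR}.

The present paper proves that order is stable under small changes of temperature
and field at \emph{every} ordered point. In two dimensions this contains the
theorem of \cite{JL}. It follows that the transition is everywhere of second
order, in the sense that the order parameter and the energy are continuous while
the staggered susceptibility and the correlation length diverge. Section 2
describes the model and the two techniques. Section 3 states and proves the
results, and Section 4 lists what remains open.

\section{Model description and the analytical techniques}

\subsection{Model}
Spins $S_x=\pm1$ occupy the tube $(\Z/n\Z)\times\Z$, with $n\ge4$ even, or its
wide limit $\Z^2$. The layers are drawn as horizontal rows. With $k_B=1$ and
$J_1=J_2=-J<0$, the Hamiltonian of \cite{EP} is
\begin{equation}
H=J\sum_{\langle x,y\rangle}S_xS_y-B\sum_xS_x .
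\end{equation}
If a site with $S_x=-1$ is called a particle, the Boltzmann weight is
proportional to
\begin{equation}\label{weight}
z^{\#\text{particles}}\,\gamma^{\#\text{adjacent pairs of particles}},
\qquad z=e^{(8J-2B)/T},\quad \gamma=e^{-4J/T}.
\end{equation}
The parameter $p=(z,\gamma)$ ranges over $\mathcal P=(0,\infty)\times[0,1)$. The
line $\gamma=0$ is the hard-square gas. A constant is \emph{absolute} if it does
not depend on $p$ or on any length.

All signs below refer to the staggered spins $\sigma_x=(-1)^{x_1+x_2}S_x$. An
edge has weight $\gamma$ if its even end is $-$ and its odd end is $+$, and
weight $1$ otherwise. For finite $V$, let $\mu_V^\eta$ be the Gibbs distribution
with spins $\eta$ on the outer boundary $\partial V$. Its weight involves the
sites of $V$ and the edges with an end in $V$.

Paths use nearest-neighbour steps, and a $+$ path is one whose spins are all $+$.
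A \emph{slab} is a set of consecutive rows, and a \emph{crossing} of it is a path
in it from its first row to its last. The \emph{rim} of a rectangle consists of
its extreme rows and columns. Its \emph{roof} consists of its top row and its two
side columns. The following standard facts are used (see \cite{GHM,GH}).
\begin{enumerate}
\item[(F1)] \emph{Monotonicity.} The weights satisfy the FKG lattice condition,
also for $\gamma=0$. Hence $\mu_V^\eta$ is stochastically increasing in $\eta$,
and increasing events are positively correlated, as are decreasing events. By the
Markov property, its restriction to $V'\subset V$ lies between $\mu^-_{V'}$ and
$\mu^+_{V'}$.
\item[(F2)] \emph{Symmetry.} Every lattice isometry is a symmetry of
\eqref{weight}. One that exchanges the two sublattices also reverses all the
$\sigma_x$. Examples are a unit translation, a reflection in a line midway
between two rows or columns, and a quarter turn about the centre of a plaquette.
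\item[(F3)] \emph{Planarity.} Two paths in a rectangle whose end points alternate
along the rim have a common site.
\end{enumerate}

For even $W$, let $Q_W=(-W/2,W/2]^2\cap\Z^2$. The states $\mu^\pm_{Q_W}$ converge
to the largest and smallest Gibbs states $\mu^\pm$. The spontaneous staggered
magnetization and the reduced staggered susceptibility are
\begin{equation}
M_s=\inf_Wm(W),\quad m(W)=\mu^+_{Q_W}(\sigma_0=+)-\mu^-_{Q_W}(\sigma_0=+),
\qquad \chi_s=\sum_{x}\Cov_{\mu^+}(\sigma_0,\sigma_x).
\end{equation}
The Gibbs state on $\Z^2$ is unique exactly when $M_s=0$.

The transfer matrix of the tube is symmetric. It is primitive on the allowed
rows, because the row without particles is compatible with all of them. So the
infinite tube has a single state $\nu_n$, which inherits positive correlations
and (F2). Its rows form a reversible Markov chain with stationary law $\pi$,
eigenvalues $1=\theta_0>|\theta_1|\ge|\theta_2|\ge\dots$ and orthonormal
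eigenfunctions $\phi_0=1,\phi_1,\dots$ The correlation length along the tube is
\begin{equation}
\xi_n=-1/\ln|\theta_1| .
\end{equation}
\begin{enumerate}
\item[(F4)] Start the chain once from the all-plus row and once from the
all-minus row. If the two probabilities of every increasing event of row $d$
differ by $O(t^d)$, then $|\theta_1|\le t$.
\end{enumerate}
Indeed, by (F1) the same bound holds for any two starting rows, and the
nonconstant function $\phi_1$ is a linear combination of indicators of increasing
events.

\subsection{Technique 1: Crossing probabilities}
The lemmas of this subsection also hold with the two signs interchanged.

\begin{lemma}[Screening]\label{screen}
Let $F\subset\partial V$, and let $\mathcal C$ be the set of sites joined to a
neighbour of $F$ by a $-$ path in $V$. Let $\sigma^F$ be $\sigma$ with the spins
of $\mathcal C$ changed to $+$, and let $\eta^F$ be $\eta$ with the spins of $F$
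changed to $+$. Under $\mu_V^\eta$, the conditional law of $\sigma^F$ given
$\mathcal C$ dominates $\mu_V^{\eta^F}$.
\end{lemma}
\begin{proof}
Let $K$ consist of $\mathcal C$ and the sites of $V$ adjacent to
$\mathcal C\cup F$. Prescribing $\mathcal C$ means prescribing $-$ on
$\mathcal C$ and $+$ on $K\setminus\mathcal C$. The spins of $V\setminus K$ then
have the Gibbs distribution with boundary spins $+$ in $K$ and $\eta$ in
$\partial V\setminus F$. By (F1) this dominates the restriction of
$\mu_V^{\eta^F}$. On $K$ itself $\sigma^F=+$.
\end{proof}

\begin{lemma}\label{half}
Each of the following events has $\mu_Q^\eta$-probability at most $1/2$.
\begin{enumerate}
\item[(a)] $Q$ is a square of even side and $\eta=+$ along two opposite sides.
The event is that a $-$ path joins the other two sides.
\item[(b)] $Q$ is a square of even side and $\eta$ is arbitrary. The event is
that some $-$ cluster of $Q$ meets the top and bottom rows but neither side
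column.
\item[(c)] $Q$ is a rectangle of even width with left and right halves $Q',Q''$,
and $\eta$ is arbitrary. The event is that some site $v$ in the bottom row of
$Q'$ has a $-$ path in $Q$ to the roof of $Q$, but has neither a $-$ path in $Q'$
to that roof nor a $-$ path in $Q$ to the bottom row of $Q''$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) By (F1) we may put $-$ along the other two sides. A quarter turn then
preserves the boundary condition and maps the event to a $+$ crossing in the
other direction. By (F3) the two events are disjoint.

(b) Apply Lemma \ref{screen} with $F$ the left and right parts of $\partial Q$.
The cluster is still present in $\sigma^F$, so (a) gives the bound.

(c) Let $\mathcal C$ be the set of sites joined to the roof by a $-$ path in
$Q'$. Let $K'$ consist of $\mathcal C$, its neighbours in $Q'$, and the part of
the roof in $Q'$. Let $K''\subset Q''$ be the mirror image of $K'$, and put
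$V=Q\setminus(K'\cup K'')$. Condition on $\mathcal C$ and on the spins of $K''$.
This fixes exactly the spins of $K'\cup K''$. No site of $\mathcal C$ is adjacent
to $V$, so all sites of $K'\cap\partial V$ are $+$. The rest of $\partial V$ lies
in $K''$, below $Q'$, or below $Q''$. Call the last part $F$.

Let $N$ be the event that a $-$ path in $V$ joins the bottom row of $Q'$ to a
neighbour of $K''$. On the event in (c), $v$ belongs to $V$. Its $-$ path to the
roof must leave $V$, and can do so only into $K''$. This path has no $-$
connection to the bottom row of $Q''$, so $\sigma^F\in N$. By Lemma \ref{screen}
and (F1), the conditional probability is at most $\mu_V^\zeta(N)$, where
$\zeta=+$ on $K'$ and below $Q''$, and $\zeta=-$ on $K''$ and below $Q'$.

The reflection exchanging $Q'$ and $Q''$ preserves $\mu_V^\zeta$. It maps $N$ to
the event that a $+$ path in $V$ joins the bottom row of $Q''$ to a neighbour of
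$K'$. Suppose both events occur. Continue the first path to the roof inside $K''$
and the second inside $K'$. The two resulting paths are disjoint and their end
points alternate, contrary to (F3). Thus $\mu_V^\zeta(N)\le1/2$.
\end{proof}

Fix an even $r\ge2$ and put $I_j=(jr,(j+1)r]\times\{1\}$. For a sign $s$, let
$E_0^s$ be the event that an $s$ path in the rectangle $(-10r,11r]\times[1,7r]$
joins $I_0$ to its roof. Let $E_j^s$ be its translate by $jr$ columns. Put
$\delta=1/125$.

\begin{lemma}\label{rsw}
Let $\nu$ be a measure on the plane, or on a tube with $n\ge22r$. Suppose that it
has positive correlations, is invariant under the shift by two columns, and has
the Gibbs conditional distributions in rows $1,\dots,7r$. Then
$\nu(E_0^s)\le1-\delta$ for at least one sign $s$.
\end{lemma}
\begin{proof}
Suppose that both probabilities exceed $1-\delta$. On $E_0^+$, a $+$ path in
$R=(-2r,3r]\times[1,7r]$ joins $I_0$ to the top row, the right column or the left
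column of $R$. By positive correlations, the product of the three failure
probabilities is less than $\delta$. So one of the three events has probability
above $4/5$.

Suppose it is the first. Then this event, its translate by $2r$, and $E_1^-$
occur together with probability above $3/5-\delta>1/2$. In the square
$(-2r,5r]\times[1,7r]$, the $-$ path from $I_1$ reaches the roof. The $+$ paths
from $I_0$ and $I_2$ keep its cluster away from the side columns. This
contradicts Lemma \ref{half}(b).

Suppose it is the second. Then this event, $E_1^-$ and $E_2^+$ occur together
with probability above $4/5-2\delta>1/2$. Take $Q=(-2r,8r]\times[1,7r]$, whose
left half is $R$. The $-$ path from $I_1$ and the $+$ path from $I_2$ both reach
the roof of $Q$. Let $v\in I_1$ be the start of the former. The $+$ path from
$I_0$ blocks every $-$ path in $R$ from $v$ to the roof of $Q$. The $+$ path from
$I_2$ blocks every $-$ path in $Q$ from $v$ to the bottom row of the right half.
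This contradicts Lemma \ref{half}(c). The third case is the mirror image of the
second.
\end{proof}

On a tube, every $s$ crossing of these $7r$ rows realizes one of
$\lceil n/r\rceil$ events $E_j^s$. Suppose that $\nu$ is also invariant under the
reflection in the mid-line of the slab, which exchanges the signs. Lemma
\ref{rsw} and positive correlations then give, for \emph{each} sign,
\begin{equation}\label{ring}
\nu(\text{the }7r\text{ rows have no }s\text{ crossing})\ge\delta^{\lceil n/r\rceil}.
\end{equation}

\subsection{Technique 2: Two replicas}
Draw $\sigma$ and $\sigma'$ independently from $\mu_V^\eta$ and $\mu_V^{\eta'}$.
Call a site \emph{positive} if $(\sigma_x,\sigma'_x)=(+,-)$ and \emph{negative}
if $(\sigma_x,\sigma'_x)=(-,+)$. Each edge with an end in $V$ whose ends are both
positive or both negative is declared open with probability $1-\gamma$,
independently. All other edges are closed \cite{CMR}. Write $\PP_V^{\eta,\eta'}$
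for the joint law and $\leftrightarrow$ for connection by an open path.

Exchanging $\sigma$ and $\sigma'$ on an open cluster preserves the joint weight.
Indeed, the site factors and the factors of edges with an end where
$\sigma=\sigma'$ are symmetric. An open edge has weight $1-\gamma$. A closed edge
between two sites of disagreement has weight $\gamma$, whether or not their types
are equal. Exchanging clusters that avoid $\partial V$ therefore gives
\begin{align}
\mu_V^+(A)-\mu_V^-(A)&\le\PP_V^{+,-}(D\leftrightarrow\partial V)
&&\text{if $A$ depends only on }D\subset V,\label{infl}\\
\Cov_{\mu_V^\eta}(\sigma_x,\sigma_y)&=2\,\PP_V^{\eta,\eta}(x\leftrightarrow y)
&&\text{for }x\ne y.\label{cov}
\end{align}
For \eqref{cov}, note that the covariance is half the mean of
$(\sigma_x-\sigma'_x)(\sigma_y-\sigma'_y)$.

Now let $V$ be the slab of the tube strictly between rows $0$ and $d$, with $d$
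even. Let $Z_{ss'}$ be its partition function when these two rows have constant
signs $s$ and $s'$. If the two rows are not connected, exchange the replicas on
row $d$ and on all clusters attached to it. This is a weight-preserving bijection
onto the configurations counted by $Z_{+-}Z_{-+}$. Hence
\begin{equation}\label{ratio}
\PP_V^{+,-}(\text{row }0\not\leftrightarrow\text{row }d)
=\frac{Z_{+-}Z_{-+}}{Z_{++}Z_{--}}=\Big(\frac{g_d}{f_d}\Big)^2 .
\end{equation}
Here $f_d=k_d(+,+)=k_d(-,-)$ and $g_d=k_d(+,-)=k_d(-,+)$, where
\[
k_d(s,s')=\frac{\nu_n(\text{row $0$ is all }s,\ \text{row $d$ is all }s')}{\pi(s)\pi(s')}
=\sum_j\theta_j^d\,\phi_j(s)\phi_j(s').
\]
Relations of this kind are used for random-field models in \cite{AHP,DHX}. The
spectral sum gives $f_d\ge1$ and
$f_d-g_d=\frac12\sum_{j\ge1}\theta_j^d(\phi_j(+)-\phi_j(-))^2$. Positive
correlations give $g_d\le1$. Thus
\begin{equation}\label{spec}
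g_d\le1\le f_d,\qquad f_{2d}-g_{2d}\le e^{-d/\xi_n}f_d .
\end{equation}

One more property is immediate from the construction.
\begin{enumerate}
\item[(F5)] Given the spins, the probability that an open path of positive sites
joins two given sets inside a given region is increasing in $\sigma$ and
decreasing in $\sigma'$.
\end{enumerate}

\section{Results and discussion}

\begin{theorem}\label{main}
There are absolute constants $c,C,n_0>0$ such that each $p\in\mathcal P$ belongs
to exactly one of the following regimes.
\begin{enumerate}
\item[{\rm(PM)}] $M_s=0$, and $\xi_n$ is bounded in $n$.
\item[{\rm(CR)}] $M_s=0$, $\chi_s=\infty$, and $cn\le\xi_n\le Cn$ for all even
$n\ge n_0$.
\item[{\rm(AF)}] $M_s>0$, and $\xi_n\ge e^{\kappa n}$ for some
$\kappa=\kappa(p)>0$ and all large even $n$.
\end{enumerate}
The regimes {\rm(PM)} and {\rm(AF)} are open subsets of $\mathcal P$.
\end{theorem}

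\begin{theorem}\label{order}
Let $p_c=(z_c,\gamma_c)\in\mathcal P$ be any boundary point of the ordered region
$\{M_s>0\}$. Then $p_c$ lies in {\rm(CR)}, and its Gibbs state is unique. As
$p\to p_c$, all Gibbs states at $p$ converge to this state, $M_s(p)\to0$ and
$\chi_s(p)\to\infty$. In particular, the energy, the entropy and the uniform
magnetization per site have no jump. Moreover, with absolute constants $C',b>0$,
\begin{equation}\label{holder}
M_s(p)\le C'\Delta^b,\qquad \Delta=|\ln(z/z_c)|+|\ln(\gamma/\gamma_c)|,
\end{equation}
whenever $\gamma,\gamma_c>0$. For hard squares, $\gamma=\gamma_c=0$, the same
bound holds with $\Delta=|\ln(z/z_c)|$.
\end{theorem}

The proof characterizes (AF) and (PM) by strict inequalities in finite boxes.

\subsection{Crossing results}
Let $q_n(W)$ be the probability that a slab of $W$ rows of the tube, with $+$
boundary rows at both ends, has no $+$ crossing. By (F2) it does not depend on
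the position of the slab. By (F1) it is nondecreasing in $W$.

For even $W$, take a $5W\times W$ box with $+$ boundary condition. Let $a(W)$ be
the probability that no $+$ path crosses its central $3W\times W$ rectangle in
the short direction. The box has a symmetry that exchanges the sublattices. So
$a(W)$ does not depend on the position or orientation of the box, and it is
unchanged when all signs are reversed.

\subsubsection*{Changing the length of the tube}
\begin{lemma}\label{renorm}
There is an absolute constant $\Gamma$ such that, for $n\ge44$, $W_0\ge256$ and
$W\ge1$,
\[
q_n(W)\le q_n(W_0)\,e^{\Gamma n/W_0}\,W^\Gamma .
\]
\end{lemma}
\begin{proof}
Consider a slab of $h\ge96$ rows, with $h$ divisible by $6$, that has one $+$
boundary row and one $-$ boundary row. Its state is invariant under the
reflection in its mid-line. Let $r$ be the largest even integer not exceeding
$\min(h/21,n/22)$, and apply \eqref{ring} to the central $7r$ rows. For each sign
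$s$, this gives
\begin{equation}\label{push}
\text{Prob}(\text{the middle third has no $s$ crossing})\ge\delta^{45(1+n/h)}.
\end{equation}

Let $w\ge32$ be even, and let $P$ be the state of rows $1,\dots,9w$ with $+$ at
both ends. Define
\[
G=\{\text{rows }3w+1,\dots,9w\text{ have no $+$ crossing}\},\quad
G'=\{\text{rows }w+1,\dots,2w\text{ have no $-$ crossing}\}.
\]

First, let $\mathcal C$ be the set of sites joined to row $1$ by a $+$ path. With
probability $q_n(9w)$ it does not reach row $9w$. In that case changing its spins
to $-$ does not affect $G$. By Lemma \ref{screen} with the signs interchanged,
the changed configuration is conditionally dominated by the state with $-$ at the
bottom and $+$ at the top. Hence \eqref{push} gives
$P(G)\ge q_n(9w)\,\delta^{45(1+n/w)}$.

Second, $G$ depends only on the rows above row $3w$. Given these rows, the law of
rows $1,\dots,3w$ dominates the state with $+$ at the bottom and $-$ at the top.
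Hence \eqref{push} gives $P(G'\mid G)\ge\delta^{45(1+n/w)}$.

Third, condition on rows $1,\dots,w$. Apply Lemma \ref{screen} to the other $8w$
rows, with $F$ equal to row $w$. On $G'$, the configurations $\sigma^F$ and
$\sigma$ agree above row $2w$. So on $G\cap G'$ the configuration $\sigma^F$ has
no $+$ crossing of these $8w$ rows, and $P(G\cap G')\le q_n(8w)$. The three
bounds give
\begin{equation}\label{step}
q_n(9w)\le q_n(8w)\,\delta^{-90(1+n/w)} .
\end{equation}

Let $w_0$ be the largest even integer not exceeding $W_0/8$, and $w_{j+1}$ the
largest even integer not exceeding $9w_j/8$. Then $w_0\ge\max(32,W_0/16)$ and
$w_{j+1}\ge17w_j/16$. So $\sum_j1/w_j\le272/W_0$, and $8w_j\ge W$ after at most
$17\ln W$ steps. Since $q_n$ is nondecreasing, iterating \eqref{step} proves the
lemma with $\Gamma=90\cdot272\ln125$.
\end{proof}

\begin{lemma}\label{dec}
For even $W$ and $n>5W$, one has $q_n(W)\le(4a(W))^{k}$, where
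$k=\lfloor n/(5W)\rfloor$.
\end{lemma}
\begin{proof}
Place $k$ disjoint $5W\times W$ boxes in the slab. Each consists of a central
rectangle and two end squares. Let $A$ be the event that no central rectangle has
a vertical $+$ crossing. Its probability is at least $q_n(W)$. Let $D$ be the
event that no end square has a horizontal $-$ crossing.

Each square has $+$ boundary spins above and below it, and $A$ is determined
outside the squares. Applying Lemma \ref{half}(a) to one square after another
shows that $A\cap D$ has probability at least $4^{-k}q_n(W)$.

Now condition on the outside of one box, and apply Lemma \ref{screen} with $F$
the left and right parts of its boundary. If neither end square has a horizontal
$-$ crossing, then $\sigma^F=\sigma$ on the central rectangle. So the
requirements that $A\cap D$ imposes on this box have conditional probability at
most $a(W)$. Hence $A\cap D$ has probability at most $a(W)^k$.
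\end{proof}

Put $a_*=\frac14e^{-10(\Gamma+1)}$, and consider the condition
\begin{equation}\label{crit}
a(W_0)<a_*\quad\text{for some even }W_0\ge256 .
\end{equation}
The next two parts show that it is equivalent to $M_s>0$.

\subsubsection*{In the presence of order}
Assume \eqref{crit}. For $n>5W_0$ one has
$\lfloor n/(5W_0)\rfloor\ge n/(10W_0)$. Lemmas \ref{renorm} and \ref{dec} then
give
\begin{equation}\label{exp}
q_n(W)\le e^{-n/W_0}\,W^\Gamma\qquad\text{for all }W\ge1 .
\end{equation}

\emph{Proof that $M_s>0$.} Suppose that the Gibbs state $\mu$ on $\Z^2$ is
unique. Fix an even $r>W_0\ln(2/\delta)$. The reflection in the vertical mid-line
of $I_0$ preserves $\mu$ and exchanges $E_0^+$ and $E_0^-$. So Lemma \ref{rsw}
gives $\mu(E_0^+)\le1-\delta$. Choose $W$ so large that $E_0^+$ depends only on
$Q_W$ and $\mu^+_{Q_W}(E_0^+)\le1-\delta/2$. On a tube with $n>W$, consider the
slab formed by the rows of $Q_W$, with $+$ at both ends. By (F1), each $E_j^+$
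has probability at most $1-\delta/2$ there. Positive correlations give
$q_n(W)\ge(\delta/2)^{\lceil n/r\rceil}$. This contradicts \eqref{exp} as
$n\to\infty$.

\emph{Proof that $\xi_n$ grows exponentially.} Let $r$ be the largest even
integer not exceeding $n/22$. In the infinite tube take three slabs of $7r$ rows,
separated by gaps of $d$ rows. Consider the event that the outer two have no $-$
crossing and the middle one has no $+$ crossing. By \eqref{ring}, each of these
three requirements has $\nu_n$-probability at least $\delta^{44}$. Since the chain
is reversible, two events on opposite sides of a gap have covariance at most
$e^{-d/\xi_n}$ in absolute value.

For an upper bound, let $V$ be the union of the slabs and the gaps, and apply
Lemma \ref{screen} with $F=\partial V$. On the event, $\sigma^F=\sigma$ in the
middle slab, so $\sigma^F$ has no $+$ crossing of $V$. Therefore
\[
\delta^{132}-2e^{-d/\xi_n}\le q_n(21r+2d)\le e^{-n/W_0}(n+2d)^\Gamma .
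\]
For $d=\lceil e^{n/(2\Gamma W_0)}\rceil$ the right side tends to zero. So
$d/\xi_n$ stays bounded, and $\xi_n\ge e^{n/(3\Gamma W_0)}$ for large $n$.

\subsubsection*{In the absence of order}
Assume that \eqref{crit} fails. Put $\alpha=a_*^4$, and let $W\ge256$ be even.
The set $Q_{3W}\setminus Q_W$ is the union of four rectangles with sides $3W$ and
$W$. A path from a neighbour of $Q_W$ to the rim of $Q_{5W}$ crosses one of them
in the short direction. The four associated boxes with sides $5W$ and $W$ lie in
the annulus $Q_{5W}\setminus Q_W$. By (F1), for each sign $s$ and every boundary
condition on the annulus,
\begin{equation}\label{ann}
\text{Prob}(\text{no $s$ path crosses }Q_{5W}\setminus Q_W
\text{ from inside to outside})\ge\alpha .
\end{equation}

\emph{Proof that $M_s=0$.} By Lemma \ref{screen} with the signs interchanged,
$m(W)$ is at most the $\mu^+_{Q_W}$-probability that a $+$ path joins the origin
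to the rim. Applying \eqref{ann} to disjoint concentric annuli gives
\begin{equation}\label{power}
m(256\cdot5^k)\le(1-\alpha)^k\qquad(k\ge0).
\end{equation}

\emph{Proof that $\xi_n\le Cn$.} Let $n>5W$ and take a slab of $5W$ rows. Cover
its central $W$ rows by $\lceil n/W\rceil$ translates of $Q_W$. A crossing of the
slab crosses one of the corresponding annuli. So, for every boundary condition,
\begin{equation}\label{slab}
\text{Prob}(\text{the $5W$ rows have no $+$ crossing})\ge\alpha^{\lceil n/W\rceil}.
\end{equation}
For $n\ge2560$, let $W$ be the largest even integer not exceeding $n/10$. Then
rows $1,\dots,d$ have a $+$ crossing with probability at most
$(1-\alpha^{20})^{\lfloor d/(5W)\rfloor}$. Apply Lemma \ref{screen}, with the
signs interchanged and $F$ equal to row $0$, in a slab whose length tends to
infinity. It shows that the same quantity bounds the differences in (F4). Hence
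$\xi_n\le5W\alpha^{-20}\le\alpha^{-20}n$.

\medskip
Thus the ordered region is exactly the set where \eqref{crit} holds, and it has
the properties listed in (AF). Each $a(W)$ is a probability in a finite box, so
it is continuous in $p$. \emph{The ordered region is therefore open.}

\subsection{Two-replica results}
Let $X_W$ be the event that an open path of positive sites in $Q_{3W}$ joins
$Q_W$ to the rim of $Q_{3W}$. Put $u(W)=\PP^{+,-}_{Q_{15W}}(X_W)$, and consider
the condition
\begin{equation}\label{pm}
u(W)<1/60\quad\text{for some even }W\ge256 .
\end{equation}
It also defines an open subset of $\mathcal P$.

\subsubsection*{The paramagnetic regime}
Assume \eqref{pm}. The following iteration is of the type introduced by
Hammersley \cite{Ham}. For $N\ge W$, let $U(N)$ be the supremum of
$\PP_V^{+,-}(Q\leftrightarrow\partial V)$. It is taken over the plane and all
tubes with $n>17W$, all translates $Q$ of $Q_W$, and all finite $V$ that contain
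every site within $\ell^\infty$-distance $N$ of the centre of $Q$.

Let $N\ge9W$. By (F2), followed if necessary by an exchange of the replicas, we
may take $Q=Q_W$. An open path from $Q$ to $\partial V$ consists of positive
sites. It realizes $X_W$, and it contains a path from $\partial Q_{15W}$ to
$\partial V$ outside $Q_{15W}$. The set $\partial Q_{15W}$ is covered by $60$
translates of $Q_W$ whose centres are at distance $8W$ from that of $Q_W$. So the
latter path exists with probability at most $60\,U(N-8W)$. Given the spins and
edges lying outside $Q_{15W}$, the probability of $X_W$ is at most $u(W)$, by
(F1) and (F5). Hence
\[
U(N)\le60\,u(W)\,U(N-8W),
\]
and $U$ decays exponentially. By \eqref{infl}, $m(2N)\le U(N)$, so $M_s=0$. On a
tube with $n>17W$, \eqref{infl} bounds the differences in (F4) by $nU(d-W)$.
Thus $|\theta_1|^{8W}\le60u(W)<1$, and $\xi_n$ is bounded. These are the
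properties listed in (PM).

\subsubsection*{The critical regime}
Assume that both \eqref{crit} and \eqref{pm} fail. It is already known that
$M_s=0$ and $\xi_n\le Cn$. Let $W\ge256$ be even. Let $Y_W$ be the event that an
open path of positive sites crosses the upper $3W\times W$ rectangle of $Q_{3W}$
vertically. The event $X_W$ implies $Y_W$ or one of its three rotated versions. A
quarter turn followed by an exchange of the replicas preserves
$\PP^{+,-}_{Q_{15W}}$ and maps positive sites to positive sites. Hence
$\PP^{+,-}_{Q_{15W}}(Y_W)\ge1/240$.

Now draw both replicas from $\nu$, which is either the unique state $\mu$ of the
plane or $\nu_n$ with $n>15W$. Write $\PP_\nu$ for the joint law, and condition
on the spins outside $Q_{15W}$. By \eqref{ann} at scale $3W$, with probability at
least $\alpha$ the $-$ clusters of $\sigma$ in $Q_{15W}$ that meet the rim do not
meet $Q_{3W}$. Given such clusters, Lemma \ref{screen} shows that $\sigma$
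dominates $\mu^+_{Q_{15W}}$ on $Q_{3W}$. The same holds independently for
$\sigma'$, with the signs and the order reversed. By (F5),
\begin{equation}\label{rho}
\PP_\nu(Y_W)\ge\rho:=\alpha^2/240 .
\end{equation}

\emph{Proof that $\chi_s=\infty$.} Let $x$ and $y$ lie in the bottom and top rows
of the rectangle. Taking the limit $V\uparrow\Z^2$ in \eqref{cov} shows that
$\Cov_\mu(\sigma_x,\sigma_y)$ is at least twice the $\PP_\mu$-probability that
$x\leftrightarrow y$ inside the rectangle. By (F2), the covariance is invariant
under all translations. There are $3W$ choices of $x$, so \eqref{rho} gives
\[
\sum_{k\in\Z}\Cov_\mu(\sigma_0,\sigma_{(k,W-1)})\ge\frac{2\rho}{3W}.
\]
All covariances are nonnegative, and the sum of these bounds over even $W\ge256$
diverges.

\emph{Proof that $\xi_n\ge cn$.} Let $n\ge n_0=51200$, and let $w$ be the largest
even integer not exceeding $n/200$. Put $d=6w$ and $W=13w$, so that $15W<n$ and
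$2d<W$. The event $Y_W$ forces an open path of positive sites between two fixed
rows at distance $2d$. Condition on these rows and use (F1) and (F5). Then
\eqref{rho}, \eqref{ratio} and \eqref{spec} give
\[
\rho\le1-(g_{2d}/f_{2d})^2\le2(f_{2d}-g_{2d})\le2e^{-d/\xi_n}f_d .
\]
Under $\PP_V^{+,-}$, an open path between rows $0$ and $d$ contains a $+$
crossing of the intermediate rows in $\sigma$. So \eqref{ratio} and \eqref{slab}
give
\[
f_d^{-2}\ge(g_d/f_d)^2\ge q_n(d-1)\ge q_n(5w)\ge\alpha^{400}.
\]
Thus $d/\xi_n\le\ln(2\rho^{-1}\alpha^{-200})$, an absolute constant. Since
$d\ge3n/200$, this proves $\xi_n\ge cn$.

The three cases exhaust $\mathcal P$, and the three growth rates of $\xi_n$
exclude one another. Theorem \ref{main} is proved. \qed

\subsubsection*{The order of the transition}
Let $p_c$ be a boundary point of (AF). It is not in (AF), which is open. It is
not in (PM), which is open and disjoint from (AF). So it lies in (CR) and has a
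unique Gibbs state $\mu$.

The distributions $\mu_V^\eta$ are continuous in $p$. Hence every limit point of
Gibbs states as $p\to p_c$ is a Gibbs state at $p_c$, and equals $\mu$. By
compactness, all local averages converge. This gives $M_s(p)\to0$ and the
continuity of the energy and the uniform magnetization. The free energy is
continuous, so the entropy is continuous too. Each term of $\chi_s(p)$ is
nonnegative and converges, so Fatou's lemma gives $\chi_s(p)\to\infty$.

Finally, the derivative of a probability in $Q_W$ with respect to $\ln z$ or
$\ln\gamma$ is its covariance with the number of particles or of adjacent pairs.
Both numbers lie between $0$ and $3W^2$. So \eqref{power} at $p_c$ gives
\[
M_s(p)\le(1-\alpha)^k+6\,(256\cdot5^k)^2\Delta\qquad(k\ge0).
\]
For $0<\Delta\le1$, take the largest $k$ with $(25/(1-\alpha))^k\le1/\Delta$.
This proves \eqref{holder} with $b=-\ln(1-\alpha)/\ln(25/(1-\alpha))$. The other
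values of $\Delta$ are trivial, and Theorem \ref{order} is proved. \qed

\medskip
Transition points do exist. The regime (AF) contains low temperatures in a weak
field, and hard squares at large $z$ \cite{Dob}. The event $X_{256}$ requires an
open edge and a particle in a fixed finite box, so \eqref{pm} holds when $\gamma$
is close to $1$ or $z$ is small. Every continuous path from one of these regions
to the other meets a point described by Theorem \ref{order}.

\section{Conclusion}
The second-order transition reported in \cite{EP} for the G-type antiferromagnet
is a crossover at six spins per layer. In the limit of wide tubes it is a true
transition, and it has been proved here to be of second order at every point of
the phase boundary, with no restriction on the field. The boundary therefore has
no first-order segment. For hard squares, the activities with several Gibbs
states form an open set. In particular, the Gibbs state is unique at the infimum
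of that set.

Theorem \ref{main} also supports the practice of locating the transition from the
ratio $\xi_n/n$ \cite{Nig,BW}. A single tube with $n\ge n_0$ and $\xi_n>Cn$, where
$C=\alpha^{-20}$, proves that the plane is ordered. At a transition point the
ratio stays between two absolute constants. The constants obtained here are far
too crude for numerical use.

Three questions remain open. The proof does not show that (CR) is a single curve.
It does not identify the critical exponents or the singularity of the specific
heat. It uses the quarter-turn symmetry, so it does not cover unequal couplings
or the A-type and C-type antiferromagnets in a field.

\begin{thebibliography}{99}
\bibitem{EP} A. Arul Anne Elden and M. Ponmurugan, Monte Carlo investigation of
phase changes and the order of transition of Ising modeled single-walled
nanotube, arXiv:2112.12393.
\bibitem{SKK} J. Stre\v{c}ka, K. Kar\v{l}ov\'a and O. Krupnitska, arXiv:2102.09296.
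\bibitem{Ons} L. Onsager, Phys. Rev. 65 (1944) 117; C. N. Yang, Phys. Rev. 85
(1952) 808.
\bibitem{LY} T. D. Lee and C. N. Yang, Phys. Rev. 87 (1952) 410.
\bibitem{BET} R. J. Baxter, I. G. Enting and S. K. Tsang, J. Stat. Phys. 22
(1980) 465.
\bibitem{BW} H. W. J. Bl\"ote and X.-N. Wu, J. Phys. A 23 (1990) L627.
\bibitem{Dob} R. L. Dobrushin, Funct. Anal. Appl. 2 (1968) 302.
\bibitem{DKS} R. L. Dobrushin, J. Kolafa and S. B. Shlosman, Commun. Math. Phys.
102 (1985) 89.
\bibitem{vdB} J. van den Berg, Commun. Math. Phys. 152 (1993) 161.
\bibitem{DSS} J. Ding, J. Song and R. Sun, Probab. Theory Relat. Fields 186
(2023) 477.
\bibitem{GH} H.-O. Georgii and Y. Higuchi, Percolation and number of phases in
the 2D Ising model, arXiv:math/9907186.
\bibitem{JL} J. Jiang and S. Lang, Phase transition in the antiferromagnetic
Ising model with external field, arXiv:2610.05184.
\bibitem{DSTan} E. Davies, J. S. Sandhu and B. Tan, First-order phase transitions
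in the hard-core model, arXiv:2608.00449.
\bibitem{DT} H. Duminil-Copin and V. Tassion, Renormalization of crossing
probabilities in the planar random-cluster model, arXiv:1901.08294.
\bibitem{DST} H. Duminil-Copin, V. Sidoravicius and V. Tassion, Commun. Math.
Phys. 349 (2017) 47.
\bibitem{DGPS} H. Duminil-Copin, A. Glazman, R. Peled and Y. Spinka, J. Eur.
Math. Soc. 23 (2021) 315.
\bibitem{Rus} L. Russo, Commun. Math. Phys. 67 (1979) 251.
\bibitem{BD} V. Beffara and H. Duminil-Copin, Probab. Theory Relat. Fields 153
(2012) 511.
\bibitem{CMR} L. Chayes, J. Machta and O. Redner, J. Stat. Phys. 93 (1998) 17.
\bibitem{GHM} H.-O. Georgii, O. H\"aggstr\"om and C. Maes, The random geometry of
equilibrium phases, arXiv:math/9905031.
\bibitem{AHP} M. Aizenman, M. Harel and R. Peled, J. Stat. Phys. 180 (2020) 304.
\bibitem{DHX} J. Ding, F. Huang and A. Xia, arXiv:2310.12141.
\bibitem{Ham} J. M. Hammersley, Ann. Math. Statist. 28 (1957) 790.
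\bibitem{Nig} M. P. Nightingale, Physica A 83 (1976) 561.
\end{thebibliography}
\end{document}
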